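\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Av}{\mathcal{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Discrete restriction for $(x,x^3)$]{Discrete restriction for $(x,x^3)$ and the square sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B05, 11L07, 11N36, 11D45, 35Q53}
\keywords{Discrete restriction estimates, Airy equation, square sieve, determinant method}

\begin{abstract}
For an arbitrary complex sequence $a(n)$, let
\[
Ea(\alpha,\beta)=\sum_{|n|\le N}a(n)e(\alpha n^3+\beta n).
\]
We prove the conjectured estimate
$\|Ea\|_{L^p(\T^2)}\lesssim_p N^{\frac12-\frac4p}\|a\|_{\ell^2(\Z)}$
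for all $p>28/3$. At the critical exponent we show that
\[
\|Ea\|_{L^8(\T^2)}^8\lesssim_\epsilon N^{\frac13+\epsilon}\|a\|_{\ell^2(\Z)}^8,
\]
which extends Wooley's eighth moment bound for the unweighted sum to all square-summable coefficients.
\end{abstract}
\maketitle

\section{Introduction}

The discrete restriction problem for the curve $(x,x^3)$ concerns the operator
\[
Ea(\alpha,\beta):=\sum_{|n|\le N}a(n)e(\alpha n^3+\beta n),
\]
where $e(t)=e^{2\pi it}$ and $\alpha,\beta\in\T=\R/\Z$. Estimates for $E$ are Strichartz estimates for the periodic Airy equation. Hughes and Wooley \cite{HW} state the expected bounds as follows.

\begin{conjecture}\label{conj}
For every $p\ge 1$, uniformly in $N$ and $a$, one has
\begin{equation}\label{eq:sharp}
\|Ea\|_{L^p(\T^2)}\lesssim_p\bigl(1+N^{\frac12-\frac4p}\bigr)\|a\|_{\ell^2(\Z)}.
\end{equation}
\end{conjecture}

A weaker form of the conjecture asks that, for all $\epsilon>0$,
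\begin{equation}\label{eq:eps}
\|Ea\|_{L^p(\T^2)}\lesssim_{p,\epsilon}N^\epsilon\bigl(1+N^{\frac12-\frac4p}\bigr)\|a\|_{\ell^2(\Z)}.
\end{equation}
Bourgain \cite{Bou} proved \eqref{eq:eps} for $p\le6$. Above the critical exponent $p=8$, it was obtained for $p\ge14$ by Hu and Li \cite{HL}, for $p\ge12$ by Lai and Ding \cite{LD}, and for $p\ge10$ by Hughes and Wooley \cite{HW}. Interpolating between the sixth and tenth moments gives $\|Ea\|_8^8\lesssim_\epsilon N^{1/2+\epsilon}\|a\|_2^8$. Lai and Wu \cite{LW} recently lowered the exponent $1/2$ here to $1/2-1/47500$.

More is known for bounded coefficients. When $a$ is identically $1$, Wooley \cite{Woo} bounded the eighth moment by $N^{13/3+\epsilon}$ and the ninth by $N^{5+\epsilon}$. Maldague \cite{Mal} extended the latter bound to all sequences with $|a(n)|\le1$. Both proofs use the translation invariance of the unweighted sum, and they do not give corresponding bounds in terms of $\|a\|_2$. We prove the following estimates for arbitrary coefficients.

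\begin{theorem}\label{thm:main}
Conjecture~\ref{conj} holds for every $p>28/3$, and \eqref{eq:eps} holds at $p=28/3$.
\end{theorem}

\begin{theorem}\label{thm:eight}
Let $N\ge2$ and $\|a\|_{\ell^2(\Z)}\le1$. Then
\begin{equation}\label{eq:eight}
\int_{\T^2}|Ea|^8\lesssim_\epsilon N^{\frac13+\epsilon}.
\end{equation}
Moreover, there is an absolute constant $C$ such that
\begin{equation}\label{eq:eighthigh}
\int_{|Ea|\ge CN^{1/4}\log N}|Ea|^8\lesssim_\epsilon N^\epsilon.
\end{equation}
\end{theorem}

The bound \eqref{eq:eight} contains Wooley's eighth moment estimate, and its proof makes no use of Vinogradov's mean value theorem. The bound \eqref{eq:eighthigh} is an $\ell^2$ version of \cite[Theorem~2]{Mal}, where the coefficients are measured in $\ell^4$. We do not reach the conjectured estimate at $p=8$.

In Section~\ref{sec:reduction} we reduce both theorems to an $L^{10/3}$ estimate for sums whose frequencies are chords $(h,l)=(n-m,n^3-m^3)$. This is a one-step form, with a prime modulus, of the high-low method of Guth, Maldague and Wang \cite{GMW}. That method was applied to the present problem in \cite{Mal}, and chords divisible by a prime also appear in \cite{LW}.

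We then use two arithmetic properties of a chord. First, $3h(4l-h^3)$ is a square. In Section~\ref{sec:sieve} this lets us apply Heath-Brown's square sieve \cite{HB84} to the Fourier coefficients of a function supported on a level set. The sieve shows that a large level set must concentrate on cosets of finite subgroups of $\T^2$, and we rule this out by a variance estimate. Averages over such cosets, for many primes at once, were recently used in \cite{Sq} to bound the $\Lambda(4)$ constant of the squares.

Second, $h$ divides $l$. Lai and Wu \cite{LW} used this to show that sets of chords have large difference sets. For sparse sequences our variance estimate needs a stronger statement, which we prove in Section~\ref{sec:popular}. It rests on a divisor bound for planar point sets, established in Section~\ref{sec:divisor}.

Throughout, $N\ge2$. We write $A\lesssim B$ when $|A|\le CB$ for a constant $C$, and $A\lessapprox B$ when $A\lesssim_\epsilon N^\epsilon B$ for every $\epsilon>0$. Thus a non-zero integer of size $N^{O(1)}$ has $\lessapprox1$ divisors. Vertical bars around a set denote its measure or its cardinality. We put $x=(\beta,\alpha)$ and $\gamma(n)=(n,n^3)$. Finally, for $d\in\N$ we set
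\[
V_d=(d^{-1}\Z/\Z)^2\quad\text{and}\quad \Av_df(x)=d^{-2}\sum_{v\in V_d}f(x+v).
\]
The operator $\Av_d$ is the orthogonal projection of $L^2(\T^2)$ onto the functions with frequencies in $d\Z^2$.

\section{The proof of Theorems~\ref{thm:main} and \ref{thm:eight}}\label{sec:reduction}

Define the sets of chords
\[
\Gamma=\{\gamma(n)-\gamma(m):1\le m<n\le N\}\quad\text{and}\quad\Gamma_q=\{(h,l)\in\Gamma:q\mid h\}.
\]
If $(h,l)=\gamma(n)-\gamma(m)$ and $u=n+m$, then
\begin{equation}\label{eq:chord}
h\mid l\quad\text{and}\quad 4l-h^3=3hu^2.
\end{equation}
In particular, an element of $\Gamma$ determines $n$ and $m$. Both of our theorems follow from the next one, whose proof occupies Sections~\ref{sec:chords} to \ref{sec:sieve}.

\begin{theorem}\label{thm:chord}
Let $q\le N$ be prime and put $H=N/q$. If $G$ has frequencies in $\Gamma_q$ and $\|G\|_{L^2(\T^2)}\le1$, then
\begin{equation}\label{eq:tenthirds}
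\int_{\T^2}|G|^{10/3}\lessapprox H^{1/3}
\end{equation}
and
\begin{equation}\label{eq:high}
\int_{|G|^2\ge18H\log^2N}|G|^4\lessapprox1.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:eight}]
Let $F(x)=\sum_{n=1}^Na(n)e(\gamma(n)\cdot x)$ and $S=\{|F|\ge\lambda\}$, where $5\le\lambda\le N^{1/2}$. We shall show that $\lambda^8|S|\lessapprox N^{1/3}$, and that $\lambda^8|S|\lessapprox1$ once $\lambda$ exceeds a large multiple of $N^{1/4}\log N$. The same bounds then hold for the sum over negative $n$, by reflection, and the theorem follows on summing over dyadic $\lambda$.

For a prime $q\in(\lambda^2/4,\lambda^2/2]$, let $F_r$ be the part of $F$ with $n\equiv r\pmod q$, and put $g=\sum_{r\bmod q}|F_r|^2$. Then $g\le1+2|G|$, where
\[
G(x)=\sum_{\substack{1\le m<n\le N\\ q\mid n-m}}a(n)\overline{a(m)}\,e\bigl((\gamma(n)-\gamma(m))\cdot x\bigr).
\]
There are $\gtrsim\lambda^2/\log N$ such primes, and each difference $n-m$ is divisible by $O(\log N)$ of them. We may therefore fix $q$ so that $\sigma=\|G\|_2$ satisfies
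\[
\sigma^2\lesssim\lambda^{-2}\log^2N.
\]

For $v\in V_q$ we have $F_r(x+v)=e(\gamma(r)\cdot v)F_r(x)$, so $g$ is invariant under $V_q$. By \eqref{eq:chord}, a non-zero element of $(\Z/q\Z)^2$ has at most two representations as $\gamma(r)-\gamma(r')$. Orthogonality on $V_q$ and Cauchy's inequality thus give $\Av_q|F|^4\le3g^2$. Also $|F|^2\le qg$, so $g\ge2$ on $S$. Where $g\ge2$ we have $|G|\ge1/2$ and $g\le4|G|$. Hence
\begin{equation}\label{eq:highlow}
\lambda^4|S|\le\int_{g\ge2}|F|^4\le3\int_{g\ge2}g^2\le48\int_{|G|\ge1/2}|G|^2.
\end{equation}

We may suppose that $\sigma>0$, and apply Theorem~\ref{thm:chord} to $G/\sigma$, noting that $H\le4N/\lambda^2$. By \eqref{eq:tenthirds}, the last integral is
\[
\lesssim\int_{\T^2}|G|^{10/3}\lessapprox H^{1/3}\sigma^{10/3}\lessapprox N^{1/3}\lambda^{-4}.
\]
If $\lambda$ exceeds a large multiple of $N^{1/4}\log N$, then $(2\sigma)^{-2}\ge18H\log^2N$. In that case \eqref{eq:high} shows that the same integral is $\lessapprox\sigma^4\lessapprox\lambda^{-4}$. Both claims now follow from \eqref{eq:highlow}.
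\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\|a\|_2=1$, so that $|Ea|\lesssim N^{1/2}$. Splitting at the height $CN^{1/4}\log N$ and using Theorem~\ref{thm:eight}, we find that
\[
\int_{\T^2}|Ea|^{28/3}\lessapprox(N^{1/4})^{4/3}N^{1/3}+(N^{1/2})^{4/3}\lesssim N^{2/3}.
\]
This is \eqref{eq:eps} at $p=28/3$.

To remove the $\epsilon$ for larger $p$ we proceed as in \cite{HW}. By a theorem of Henriot and Hughes (\cite[Theorem~1.4]{HH} with $d=1$ and $k=3$), there is $\zeta>0$ such that
\[
\int_{|Ea|\ge N^{1/2-\zeta}}|Ea|^p\lesssim_pN^{p/2-4}\qquad(p>8).
\]
When $p>28/3$, the integral over the complementary set is
\[
\lesssim_\epsilon N^{(1/2-\zeta)(p-28/3)+2/3+\epsilon}=N^{p/2-4-\zeta(p-28/3)+\epsilon},
\]
and \eqref{eq:sharp} follows on taking $\epsilon$ small.
\end{proof}

\section{Elementary estimates for chords}\label{sec:chords}

Call $X\subset\Gamma$ \emph{admissible} if the map $(h,l)\mapsto4l-h^3$ is injective on $X$. By \eqref{eq:chord} and the divisor bound, $\Gamma$ can be partitioned into $\lessapprox1$ admissible sets. A \emph{column} of $X$ is a set of the form $X_h=X\cap(\{h\}\times\Z)$.

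\begin{lemma}\label{lem:chords}
Let $X\subset\Gamma$ be admissible, and let $\eta=(s,t)\in\Z^2\setminus\{0\}$.
\begin{enumerate}
\item[(i)] For each $h'$, there are $\lessapprox1$ pairs $(\xi,\xi')\in X\times X_{h'}$ with $\xi-\xi'=\eta$.
\item[(ii)] If $s=0$, there are $\lessapprox1$ pairs $(\xi,\xi')\in\Gamma^2$ with $\xi-\xi'=\eta$.
\item[(iii)] Each non-vertical line contains $\lessapprox1$ points of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For non-zero integers $A,B,C$, the equation $Ay^2+Bz^2=C$ has $O_\epsilon((|ABC|P)^\epsilon)$ solutions with $1\le y,z\le P$; see \cite[Lemma~3.5]{VW}. In (i) we have $h=h'+s$ and
\[
3hu^2-3h'u'^2=4t-h^3+h'^3.
\]
If a pair exists, then the right hand side is non-zero by admissibility, so (i) follows. In (ii) we have $4t=3h(u-u')(u+u')$, and the divisor bound suffices.

A non-vertical line through two points of $\Gamma$ has an equation $Al=Bh+C$, with integers $A\ne0$, $B$ and $C$ of size $O(N^4)$. Its points in $\Gamma$ satisfy $h\mid C$, which proves (iii) if $C\ne0$. If $C=0$, they satisfy $A(3u^2+h^2)=4B$, and we use the bound for binary forms again.
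\end{proof}

The proof of \eqref{eq:high} is Maldague's slice energy argument \cite[\S3.2]{Mal}, applied after sorting the columns by size.

\begin{proof}[Proof of \eqref{eq:high}]
Write $G=\sum_he(\beta h)G_h(\alpha)$, a sum of at most $H$ terms, and list these in decreasing order of $\|G_h\|_2$. For $j\ge0$, let $I_j$ be the set of $h$ whose position in the list lies in $[2^j,2^{j+1})$. At most $3\log N$ of the sets $I_j$ are non-empty. Put
\[
G^{(j)}=\sum_{h\in I_j}e(\beta h)G_h(\alpha)\quad\text{and}\quad\Theta_j(\alpha)=\sum_{h\in I_j}|G_h(\alpha)|^2.
\]
The mean $\theta_j$ of $\Theta_j$ is at most $1$, and $\|G_h\|_2^2\le2^{-j}$ for $h\in I_j$. By Lemma~\ref{lem:chords}(ii) and Cauchy's inequality,
\[
\|\Theta_j-\theta_j\|_2^2\lessapprox\sum_{h\in I_j}\|G_h\|_2^4\le2^{-j}.
\]
Now $|G^{(j)}|^2\le\min(2^j,H)\Theta_j$ and $\int_\T|G^{(j)}|^2\,d\beta=\Theta_j$. Therefore
\[
\int_{|G^{(j)}|^2\ge2H}|G^{(j)}|^4\le2^j\int_{\Theta_j\ge2}\Theta_j^2\,d\alpha\le2^{j+2}\|\Theta_j-\theta_j\|_2^2\lessapprox1.
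\]
At each point we have $|G^{(j)}|\ge|G|/(3\log N)$ for some $j$, and \eqref{eq:high} follows.
\end{proof}

\section{A divisor bound in the plane}\label{sec:divisor}

In this section we bound the number of moduli for which a point of a planar set is congruent to another point of the set. Theorem~\ref{thm:divisor} below is an arithmetic analogue of the Guth--Katz bound \cite{GK} for intersections of lines in three-space. The use of a determinant divisible by many primes goes back to Heath-Brown \cite{HB02}, Helfgott and Venkatesh \cite{HV}, and Salberger \cite{Sal}.

For a finite set $U\subset\Z^2$, let $\rho_j(U)$ be the dimension of the space of functions on $U$ given by rational polynomials of degree at most $j$. Put
\[
W(U)=\sum_{j\ge0}\bigl(|U|-\rho_j(U)\bigr)\quad\text{and}\quad W_d(U)=\sum_{\mathcal C\in\Z^2/d\Z^2}W(U\cap\mathcal C).
\]
The quantity $W(U)$ is invariant under translations and dilations, and $W(U)\ge|U|-1$. Since $\rho_j$ is subadditive, we have $W_{gd}(U)\le W_g(U)$ for all $g,d\in\N$.

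In any basis of monomials for the functions on $U$, at least $|U|-\rho_j(U)$ members have degree greater than $j$. So the degrees in such a basis sum to at least $W(U)$. Equality holds if the basis is chosen greedily in order of degree.

\begin{lemma}\label{lem:W}
If $M\ge3$ and $U\subset\Z^2\cap[-M,M]^2$, then
\[
\sum_{d\ge1}W_d(U)\lesssim_\epsilon M^\epsilon W(U).
\]
\end{lemma}

\begin{proof}
We may suppose that $U$ is non-empty and $0<\epsilon<1$. Fix a prime $p$. Let $\nu(U)$ be the least $p$-adic valuation of $\det(f_i(y))_{i\le|U|,\,y\in U}$, taken over all choices of integer polynomials $f_i$. Laplace expansion gives
\[
\nu(U)\ge\sum_{\mathcal C\in\Z^2/p\Z^2}\nu(U\cap\mathcal C).
\]
Suppose that $U\cap\mathcal C=y_0+pU'$. In $f_i(y_0+pz)$, the coefficient of each monomial of degree $j$ is divisible by $p^j$. By the Cauchy--Binet formula and the remark on monomial bases, it follows that
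\[
\nu(U\cap\mathcal C)\ge W(U')+\nu(U').
\]
Iterating these two inequalities, we obtain $\nu(U)\ge\sum_{k\ge1}W_{p^k}(U)$.

The determinant of a greedy monomial basis is a non-zero integer of absolute value at most $|U|!\,M^{W(U)}$, and $|U|!\le|U|^{|U|-1}\le(9M^2)^{W(U)}$. Writing $\Lambda$ for the von Mangoldt function, we deduce that
\[
\sum_d\Lambda(d)W_d(U)\le W(U)\log(9M^3).
\]
Abbreviate $W_d(U)$ to $W_d$, and put $L=\log(72M^3)$. We apply the last inequality to each residue class of $U$ modulo $g$, translated and divided by $g$ so as to lie in $\Z^2\cap[-2M,2M]^2$. This gives $\sum_d\Lambda(d)W_{gd}\le LW_g$. Using this for $d>L$, and $W_{gd}\le W_g$ for $d\le L$, we find that
\[
\sum_d\Lambda(d)d^{-s}W_{gd}\le BW_g\qquad(s\ge\epsilon),
\]
where $B\lesssim_\epsilon L^{1-\epsilon}$.

Now let $\mathcal Z(s)=\sum_gW_gg^{-s}$, noting that $W_g=0$ for $g>2M$. For $s\ge\epsilon$ we have
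\[
-\mathcal Z'(s)=\sum_{g,d}\Lambda(d)(gd)^{-s}W_{gd}\le B\mathcal Z(s).
\]
Hence $\mathcal Z(\epsilon)\le e^{2B}\mathcal Z(2)\lesssim_\epsilon M^\epsilon W(U)$. Since $\sum_gW_g\le(2M)^\epsilon\mathcal Z(\epsilon)$, the lemma follows.
\end{proof}

By a \emph{curve} we mean the zero set of an irreducible polynomial in $\Q[h,l]$. Binyamini, Cluckers and Novikov \cite{BCN} proved that, for $M\ge3$, a curve of degree $k$ has
\begin{equation}\label{eq:BCN}
O\bigl(k^2M^{2/k}(\log M)^\kappa\bigr)
\end{equation}
rational points of height at most $M$. Here $\kappa$ and the implied constant are absolute.

\begin{theorem}\label{thm:divisor}
For each $\epsilon>0$ there is an integer $k_0\ge1$ with the following property. Let $M\ge3$, let $U\subset\Z^2\cap[-M,M]^2$, and let $T\ge|U|^{1/2}$. Suppose that every curve of degree at most $k_0$ contains at most $T$ points of $U$. Then the number of pairs $(y,d)\in U\times\N$ for which $y$ is congruent modulo $d$ to another point of $U$ is $O_\epsilon(M^\epsilon T|U|)$.
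\end{theorem}

\begin{proof}
A set $U'$ with at least two points has $|U'|\le2W(U')$, so the number of pairs is at most $2\sum_dW_d(U)$. By Lemma~\ref{lem:W}, it suffices to show that $W(U)\lesssim_\epsilon M^{\epsilon/2}T|U|$ when $U$ is non-empty.

Choose a non-zero squarefree polynomial $f$ of degree at most $2|U|^{1/2}$ vanishing on $U$. Let $f_i$ be its irreducible factors, with degrees $k_i\le2T$ and zero sets $Z_i$. Take $k_0\ge8/\epsilon$. Using the hypothesis when $k_i\le k_0$, and \eqref{eq:BCN} otherwise, we have $|U\cap Z_i|\le k_iT'$ for some integer $T'$ with $T\le T'\lesssim_\epsilon M^{\epsilon/2}T$.

Modulo $f_i$, the polynomials of degree at most $2T'$ span a space of dimension $k_i(4T'+3-k_i)/2>k_iT'$. So one of them, say $g_i$, vanishes on $U\cap Z_i$ and is not divisible by $f_i$. Then $g=\sum_ig_if/f_i$ vanishes on $U$, is coprime to $f$, and has degree at most $4T'$.

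Homogenize $f$ and $g$, and choose a rational linear form $\ell$ vanishing at none of their finitely many common projective zeros. Modulo $\ell$ they become coprime binary forms. The ideal that these generate contains every binary form of degree at least $\deg f+\deg g-1$. Thus every ternary form of degree $j\ge6T'$ agrees on $U$ with $\ell$ times a form of degree $j-1$. This gives $\rho_j(U)=\rho_{j-1}(U)$ for $j\ge6T'$. Since $\rho_j(U)=|U|$ for large $j$, we conclude that $W(U)\le6T'|U|$.
\end{proof}

\section{Popular differences of chords}\label{sec:popular}

Given $X\subset\Gamma$, write $r(\eta)$ for the number of pairs $(\xi,\xi')\in X^2$ with $\xi-\xi'=\eta$.

\begin{theorem}\label{thm:popular}
Let $X\subset\Gamma$ be admissible, with $|X|=R$, and let $\delta>0$. Then
\[
\sum_{\substack{\eta\ne0\\ r(\eta)\ge N^\delta R^{1/2}}}r(\eta)\lesssim_\delta N^\delta R^{3/2}.
\]
\end{theorem}

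We shall twice use a standard observation. Let $B_1,\dots,B_J$ be subsets of a set with at most $R$ elements, and let $t\ge1$. Then
\begin{equation}\label{eq:packing}
|B_i|^2\ge2tR\ \text{ and }\ |B_i\cap B_j|\le t\ \ (i\ne j)\quad\Longrightarrow\quad\sum_i|B_i|\le2R.
\end{equation}
Indeed, by Cauchy's inequality the sum $\Sigma=\sum_i|B_i|$ satisfies $\Sigma^2\le R(\Sigma+J^2t)\le R\Sigma+\Sigma^2/2$.

\begin{proof}[Proof of Theorem~\ref{thm:popular}]
Implied constants may depend on $\delta$. We may assume that $N$ is large, and that $R^{1/2}\ge N^\delta$, since $r(\eta)\le R$. Take $k_0$ from Theorem~\ref{thm:divisor} with $\epsilon=\delta/12$. All curves in this proof have degree at most $k_0$, and all chords and their differences lie in $[-N^3,N^3]^2$.

We count triples $(\xi,\xi',\eta)$ with $\xi,\xi'\in X$ and $\eta=\xi-\xi'\ne0$. If $\xi'\in X_{h'}$, then \eqref{eq:chord} gives
\begin{equation}\label{eq:cong}
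\xi\equiv\eta\pmod{h'}.
\end{equation}

Consider first a curve $Z$ with more than $k_0^2$ integer points in $[-N^3,N^3]^2$. By B\'ezout's theorem these points determine its equation up to a scalar. Cramer's rule then supplies a defining polynomial $f_Z$ with integer coefficients of size $N^{O(1)}$. We make three observations.
\begin{enumerate}
\item[(a)] \emph{Each $\eta\notin Z$ lies in $\lessapprox1$ triples with $\xi\in Z$.} By \eqref{eq:cong}, $h'$ divides $f_Z(\eta)\ne0$, and Lemma~\ref{lem:chords}(i) applies.
\item[(b)] \emph{There are $\lessapprox R$ triples with $\xi,\eta\in Z$.} If $Z$ is a vertical line there are none, since $h'\ne0$. If it is any other line, use Lemma~\ref{lem:chords}(iii). Otherwise $Z$ and $Z+\xi'$ are distinct curves, so each $\xi'$ leaves at most $k_0^2$ choices for $\xi$.
\item[(c)] \emph{If $Z$ is not a vertical line, there are $\lessapprox R$ triples with $\eta\in Z$.} By (b) we may suppose that $\xi\notin Z$. Given $\xi$, the integer $h'$ divides $f_Z(\xi)\ne0$. It then fixes the first coordinate of $\eta$, which leaves at most $k_0$ choices for $\eta$.
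\end{enumerate}

Starting from $X$, repeatedly remove all points on a curve that contains more than $R^{1/2}$ of the remaining points. This uses at most $R^{1/2}$ curves $Z_i$, and leaves a set $X'$ with at most $R^{1/2}$ points on any curve. Let $r_1(\eta)$ count the triples with $\xi\in X'$. Let $r_2(\eta)$ count those with $\xi,\eta\in Z_i$ for some $i$. By (a) and (b),
\[
r(\eta)\le r_1(\eta)+r_2(\eta)+\tfrac13N^\delta R^{1/2}\quad\text{and}\quad\sum_{\eta\ne0}r_2(\eta)\lessapprox R^{3/2}.
\]
It therefore suffices to bound $\sum_{\eta\in Y}r_1(\eta)$, where
\[
Y=\{\eta\ne0:r_1(\eta)\ge\tfrac13N^\delta R^{1/2}\}.
\]

Put $T=\lceil2k_0R^{1/2}\rceil$, and let $Y'$ be a maximal subset of $Y$ with at most $T$ points on any curve. Suppose that $Y''\subset Y'$ and $|Y''|\le R$. Then $X'\cup Y''$ has at most $2R$ points, and at most $2T$ on any curve. By \eqref{eq:cong}, each triple with $\xi\in X'$ and $\eta\in Y''$ produces a pair $(\eta,h')$ of the kind counted in Theorem~\ref{thm:divisor}. By Lemma~\ref{lem:chords}(i), each pair arises $\lessapprox1$ times. Hence
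\begin{equation}\label{eq:Y}
\sum_{\eta\in Y''}r_1(\eta)\lesssim N^{\delta/2}R^{3/2}.
\end{equation}
By the definition of $Y$, this is impossible if $|Y''|=R$. So $|Y'|<R$, and \eqref{eq:Y} holds with $Y''=Y'$.

By maximality, each point of $Y\setminus Y'$ lies on a curve $Z$ containing exactly $T$ points of $Y'$. By \eqref{eq:packing} with $t=k_0^2$, there are at most $R^{1/2}$ such curves. It remains to show that each of them satisfies
\[
\sum_{\eta\in Y\cap Z}r(\eta)\lessapprox R.
\]
This follows from (c) unless $Z$ is a vertical line. In that case, consider the sets $B_\eta=\{\xi\in X:\xi-\eta\in X\}$ for $\eta\in Y\cap Z$. We have $|B_\eta|=r(\eta)\ge\frac13N^\delta R^{1/2}$. For distinct $\eta$ and $\eta'$, Lemma~\ref{lem:chords}(ii) gives $|B_\eta\cap B_{\eta'}|\le r(\eta-\eta')\lessapprox1$. A second application of \eqref{eq:packing} completes the proof.
\end{proof}

\section{The proof of Theorem~\ref{thm:chord}}\label{sec:sieve}

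It remains to prove \eqref{eq:tenthirds}. We begin by decomposing $G$. Split $\Gamma_q$ into $\lessapprox1$ admissible sets. Within each, list the coefficients in decreasing order of modulus, and group those whose positions lie in $[2^j,2^{j+1})$. Such a group has at most $2^j$ coefficients, each of modulus at most $2^{-j/2}$. Finally, split each group according to the dyadic size of its columns.

There are $\lessapprox1$ pieces in all. By the triangle inequality we may therefore suppose that
\[
G(x)=\sum_{\xi\in X}c_\xi e(\xi\cdot x),\qquad|X|=R,\qquad|c_\xi|\le R^{-1/2},
\]
where $X\subset\Gamma_q$ is admissible and every non-empty column satisfies $k\le|X_h|<2k$. There are at most $\min(H,R/k)$ non-empty columns, so Lemma~\ref{lem:chords}(i) gives
\begin{equation}\label{eq:rmax}
r(\eta)\lessapprox\min(H,R/k)\qquad(\eta\ne0).
\end{equation}

The following is the variance estimate mentioned in the introduction.

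\begin{lemma}\label{lem:variance}
Let $1\le D\le\min(H,R^{1/2})$, and let $\mathcal D$ be a set of integers in $(D,4D]$ coprime to $q$. Put $\Psi_d=\Av_d|G|^2-\|G\|_2^2$. Then
\[
\sum_{d\in\mathcal D}\|\Psi_d\|_2^2\lessapprox H/D.
\]
\end{lemma}

\begin{proof}
By Parseval's identity, it suffices to show that
\begin{equation}\label{eq:variance}
\sum_{d\in\mathcal D}\ \sum_{\eta\in d\Z^2\setminus\{0\}}r(\eta)^2\lessapprox HR^2/D.
\end{equation}
A class $\mathcal C\in\Z^2/d\Z^2$ meets at most $H/d+1\le2H/D$ columns of $X$. Cauchy's inequality gives
\[
\sum_{\eta\in d\Z^2}r(\eta)=\sum_{\mathcal C}|X\cap\mathcal C|^2\le\frac{2H}{D}\sum_h\sum_{\mathcal C}|X_h\cap\mathcal C|^2.
\]
Two distinct points of a column are congruent modulo $\lessapprox1$ integers $d$. Hence
\begin{equation}\label{eq:pairs}
\sum_{d\in\mathcal D}\sum_{\eta\in d\Z^2}r(\eta)\lessapprox\frac{HR}{D}(D+k).
\end{equation}

Fix $\delta>0$. By \eqref{eq:rmax} and \eqref{eq:pairs}, the terms of \eqref{eq:variance} with $r(\eta)<N^\delta R^{1/2}$ contribute
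\[
\lessapprox N^\delta\min(R^{1/2},R/k)\frac{HR}{D}(D+k)\lesssim N^\delta HR^2/D.
\]
For the other terms we use $r(\eta)\lessapprox H$, together with the fact that each non-zero $\eta$ lies in $\lessapprox1$ of the lattices $d\Z^2$. By Theorem~\ref{thm:popular}, these terms contribute $\lessapprox N^\delta HR^{3/2}\le N^\delta HR^2/D$. As $\delta$ is arbitrary, \eqref{eq:variance} follows.
\end{proof}

For a prime $p\ge5$, let $\chi_p$ be the Legendre symbol, and put
\[
\psi_p(h,l)=\chi_p\bigl(3h(4l-h^3)\bigr).
\]
By \eqref{eq:chord}, the value of $\psi_p$ at a chord is $0$ if $p\mid hu$, and is $1$ otherwise.

\begin{lemma}\label{lem:weil}
Let $p,p'\ge5$ be distinct primes and let $d=pp'$. If $S\subset\T^2$ and $|f|\le1_S$, then
\[
\Bigl|\sum_{\xi\in\Z^2}\psi_p(\xi)\psi_{p'}(\xi)|\widehat f(\xi)|^2\Bigr|\le9d\,\|\Av_d1_S\|_2^2.
\]
\end{lemma}

\begin{proof}
For integers $s$ and $t$, the substitution $w=4l-h^3$ gives
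\[
\sum_{h,l\bmod p}\psi_p(h,l)e\Bigl(\frac{sh+4tl}{p}\Bigr)=\sum_{w\bmod p}\chi_p(w)e\Bigl(\frac{tw}{p}\Bigr)\sum_{h\bmod p}\chi_p(3h)e\Bigl(\frac{th^3+sh}{p}\Bigr).
\]
The sum over $w$ vanishes if $p\mid t$. Otherwise it has modulus $p^{1/2}$, and the sum over $h$ has modulus at most $3p^{1/2}$ by Weil's bound \cite{Weil}. Thus all Fourier coefficients of $\psi_p$ on $(\Z/p\Z)^2$ have modulus at most $3/p$. Since $V_d=V_p\oplus V_{p'}$, we may write
\[
\psi_p(\xi)\psi_{p'}(\xi)=\sum_{v\in V_d}b_ve(v\cdot\xi),\qquad|b_v|\le9/d.
\]
The sum in the lemma then equals $\sum_vb_v\int f(x+v)\overline{f(x)}\,dx$. Its modulus is at most $9d\int_S\Av_d1_S=9d\|\Av_d1_S\|_2^2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:tenthirds}]
For $\mu\ge1$, put
\[
S=\{|G|\ge\mu\},\qquad K=\mu^4|S|,\qquad D=(H\mu^2)^{1/3}.
\]
We shall prove that $K\lessapprox D$. This says that $\mu^{10/3}|S|\lessapprox H^{1/3}$. Since $\|G\|_\infty\le N$, a sum over dyadic $\mu$ then gives \eqref{eq:tenthirds}.

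Fix $\delta>0$, and suppose as we may that $N$ is large in terms of $\delta$. Three cases are immediate. If $\mu^2\ge18H\log^2N$, then $K\lessapprox1$ by \eqref{eq:high}. If $D\le N^\delta$, then $K\le\mu^2\le N^{2\delta}D$ by Chebyshev's inequality. If $D\ge R^{1/2}$, then Theorem~\ref{thm:popular} and the bound $r(\eta)\le R$ give
\[
K\le\|G\|_4^4\le R^{-2}\sum_\eta r(\eta)^2\lessapprox R^{1/2}\le D.
\]
In the remaining case we have
\begin{equation}\label{eq:range}
N^\delta<D\le\min(H,R^{1/2})\quad\text{and}\quad\mu^2\lessapprox\mu H^{1/2}=D^{3/2}.
\end{equation}

Let $\mathcal P$ be the set of primes other than $q$ in $(D^{1/2},2D^{1/2}]$, and put $P=|\mathcal P|$, so that $D^{1/2}\lessapprox P$. Let $\mathcal D$ be the set of products of two distinct primes of $\mathcal P$. For any chord, the integer $hu\le2N^2$ has $O_\delta(1)$ prime factors in $\mathcal P$. Hence $\sum_{p\in\mathcal P}\psi_p\ge P/2$ on $X$.

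Take $f=G/|G|$ on $S$, and $f=0$ elsewhere. Since $\|G\|_2\le1$, Parseval's identity and Cauchy's inequality give
\[
\mu^2|S|^2\le\Bigl|\int_{\T^2}G\overline f\Bigr|^2\le\sum_{\xi\in X}|\widehat f(\xi)|^2\le\frac4{P^2}\sum_{\xi\in\Z^2}|\widehat f(\xi)|^2\Bigl(\sum_{p\in\mathcal P}\psi_p(\xi)\Bigr)^2.
\]
Expand the square. The terms with $p=p'$ contribute at most $4|S|/P$, and we apply Lemma~\ref{lem:weil} to the others. Thus
\begin{equation}\label{eq:sieve}
\mu^2|S|^2\lessapprox D^{-1/2}|S|+\sum_{d\in\mathcal D}\|\Av_d1_S\|_2^2.
\end{equation}

The function $\varphi=\Av_d1_S$ is non-negative and invariant under $V_d$, and its integral is $|S|$. As $1_S\le\mu^{-2}|G|^2$, we have
\[
\|\varphi\|_2^2=\int_S\varphi\le\mu^{-2}\int_{\T^2}\varphi\,\Av_d|G|^2\le\mu^{-2}\bigl(|S|+\|\varphi\|_2\|\Psi_d\|_2\bigr).
\]
It follows that $\|\varphi\|_2^2\le2\mu^{-2}|S|+\mu^{-4}\|\Psi_d\|_2^2$. Insert this into \eqref{eq:sieve}, apply Lemma~\ref{lem:variance}, and multiply by $\mu^6$. In view of \eqref{eq:range}, the result is
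\[
K^2\lessapprox\mu^2D^{-1/2}K+DK+\mu^2H/D\lessapprox DK+D^2.
\]
So $K\lessapprox D$ in this case too. Since $\delta$ was arbitrary, the proof is complete.
\end{proof}

\section{Generalizations}

Our estimates hold for any pair of polynomials of degrees one and three.

\begin{theorem}
Let $\phi_1$ and $\phi_2$ be polynomials with integer coefficients, of degrees $1$ and $3$. Then Theorems~\ref{thm:main} and \ref{thm:eight} remain true for
\[
\sum_{|n|\le N}a(n)e\bigl(\beta\phi_1(n)+\alpha\phi_2(n)\bigr),
\]
with constants depending on $\phi_1$ and $\phi_2$.
\end{theorem}

\begin{proof}
Constant terms do not affect the modulus of the sum, so we may take $\phi_1(n)=cn$ and $\phi_2(n)=An^3+Bn^2+Cn$. Put $m=3An+B$. Up to additive constants,
\[
3A\phi_1(n)=cm\quad\text{and}\quad27A^2\phi_2(n)=m^3+(9AC-3B^2)m.
\]
An integer matrix with non-zero determinant preserves Haar measure on $\T^2$. The modulus of the sum therefore has the same distribution as that of $\sum_na(n)e(\alpha m^3+\beta m)$. The integers $m$ are distinct and of size $O(N)$, so Theorems~\ref{thm:main} and \ref{thm:eight} apply.
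\end{proof}

\end{document}
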